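\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\renewcommand\phi\varphi
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\F{\mathbb F}
\newcommand\one{\mathbf 1}
\newcommand\bg{\mathbf g}
\newcommand\bb{\mathbf b}
\newcommand\br{\mathbf r}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}
\newcommand\cN{\mathcal N}
\newcommand\Maj{\mathfrak M}
\newcommand\Min{\mathfrak m}
\subjclass[2020]{Primary 11N37; Secondary 11A25, 11N36, 11N64, 11N69}

\begin{document}
\title[Additive functions at consecutive integers and shifted primes]{Joint distribution in residue classes of additive functions at consecutive integers and at shifted primes}
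\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider additive functions whose values at the primes are given by polynomials, such as the sum of the prime factors of $n$. Their distribution modulo $q\le(\log x)^K$ over the integers $n\le x$ is well understood. We treat two settings in which the parity problem intervenes. First, after removing an explicit set of $o(x)$ inputs, the values at $n$ and at $n+h$ are jointly equidistributed to all admissible moduli $q\le(\log x)^{c\log\log x}$. Second, the known analogues of the Siegel--Walfisz theorem hold along the shifted primes, in the same ranges of $q$. The main step is a quantitative form of the binary Elliott conjecture for arbitrary bounded multiplicative functions, which saves up to $\exp(c(\log\log x)^2)$ on integers with normal factorization.
\end{abstract}
\maketitle

\section{Introduction}

Integer-valued functions $g_1,\dots,g_M$ are \textsf{jointly equidistributed} modulo $q$ along an infinite set of positive integers if each of the $q^M$ possible values of $\bg(n)=(g_1(n),\dots,g_M(n))$ mod $q$ occurs there with relative density $q^{-M}$. For additive functions and the set of all positive integers, Delange \cite{D69,D74} determined exactly when this happens. A standard example is the Alladi--Erd\H os function $A(n)=\sum_{p^k\parallel n}kp$, which is equidistributed to every modulus.

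One would like to let $q$ grow with the bound $x$ on the inputs. An additive function $g\colon\mathbb N\to\Z$ is \textsf{polynomially-defined} if $g(p)=G(p)$ at all primes, for some nonconstant $G\in\Z[T]$. We call a family $\bg$ of such functions \textsf{independent} if the derivatives of its defining polynomials $G_1,\dots,G_M$ are linearly independent over $\mathbb Q$. Pollack and Singha Roy \cite{PSR} proved that $A(n)$ is equidistributed uniformly for $q\le(\log x)^K$, and Akande \cite{Ak} treated a general polynomially-defined function. Singha Roy \cite{SR} found essentially optimal ranges of $q$ for independent families. He also showed that the whole range $q\le(\log x)^K$ is recovered on inputs with enough large prime factors.

These arguments vary the large prime factors of $n$ freely. That freedom is lost in two classical settings of probabilistic number theory: consecutive integers, and shifted primes (see \cite{EP,Ka,El}). There the modulus $2$ already contains the parity problem, since $(-1)^{A(n)}$ agrees with Liouville's function on odd $n$.

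For fixed moduli this obstacle has recently been overcome. After work of Tao \cite{Tao}, Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi} on logarithmic averages, the binary Elliott conjecture was proved, without a rate, in \cite{OA1}. A determinant method for shifted primes was introduced in \cite{OA2} and developed by L\"u, Wang and Wu \cite{LWW}, Lichtman \cite{Li} and Hughes \cite{Hu}. It saves any fixed power of $\log x$ on integers with enough small prime factors, when one of the two correlated functions is of M\"obius type or is von Mangoldt's function minus its sieve model \cite[Theorem 12]{Hu}. For two general multiplicative functions, the best saving we know of is a small power of $\log x$ at most scales, due to Tao and Ter\"av\"ainen \cite{TT}. Equidistribution modulo $q$ calls for a saving of $q^M$.

Our first result shows that the values at $n$ and at $n+h$ are independent in a range wider than that of the Siegel--Walfisz theorem. Put $L=\log x$ and $J=\lfloor\frac1{100}\log L\rfloor$. Let $\cP_1,\cP_2,\cP_3$ be the sets of primes $p$ with $\log p$ in
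\[
(L^{1/20},L^{1/5}],\qquad (L^{1/4},L^{2/5}],\qquad (L^{3/4},L^{9/10}]
\]
respectively. An integer normally has about $15J$ prime factors in each set. We call it \textsf{typical} if it has at least $J$ distinct prime factors in each. All but $O(x/L^{1/10})$ integers up to $x$ are typical.

\begin{thm}\label{thm:pairs}
Fix an integer $h\ne0$ and two independent families $\bg,\bg^*$, possibly equal, with $M$ members in all. Let $\cQ$ be the set of $q$ for which the $M$ functions $\bg(n),\bg^*(n+h)$ are jointly equidistributed mod $q$. There is $c=c(M)>0$ such that, as $x\to\infty$,
\[
\#\{n\le x: n,\,n+h\text{ typical},\ \bg(n)\equiv\bb,\ \bg^*(n+h)\equiv\bb^*\ (\mathrm{mod}\ q)\}\sim\frac x{q^M},
\]
uniformly in $q\le(\log x)^{c\log\log x}$ lying in $\cQ$ and in all $\bb,\bb^*$. The set $\cQ$ contains every $q$ whose prime factors are all sufficiently large.
\end{thm}

In particular, over all $n\le x$, the law of $(\bg(n),\bg^*(n+h))$ mod $q$ is within $o(1)$ of uniform in total variation throughout this range. For an asymptotic formula in every class, some restriction on the inputs is necessary; see subsection \ref{subsec:nec}.

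Erd\H os and Pomerance \cite{EP} conjectured that $A(n)=A(n+1)$ has $O(x/(\log x)^K)$ solutions $n\le x$ for every $K$. Taking $q$ to be a large prime in Theorem \ref{thm:pairs} shows that there are $O(x\exp(-c(\log\log x)^2))$ solutions with $n$ and $n+1$ typical. We prove nothing about the other solutions, so we do not settle their conjecture.

Along the shifted primes no restriction on the inputs is needed, and we obtain exactly the ranges of \cite[Theorem 1.1]{SR}. Write $D$ and $D_{\min}$ for the largest and smallest degrees of the $G_i$.

\begin{thm}\label{thm:primes}
Fix $h\ne0$, $K\ge1$, $\delta\in(0,1]$ and an independent family $\bg=(g_1,\dots,g_M)$. Let $\cQ'$ be the set of $q$ for which $\bg$ is jointly equidistributed mod $q$ along the numbers $p+h$. Then, as $x\to\infty$,
\begin{equation}\label{eq:primes}
\#\{p\le x:\bg(p+h)\equiv\bb\ (\mathrm{mod}\ q)\}\sim\frac{\pi(x)}{q^M},
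\end{equation}
uniformly in $\bb$ and in $q\le(\log x)^K$ lying in $\cQ'$, in each of the following cases.
\begin{enumerate}
\item[(i)] $M=1$, and $q$ is squarefree or $G_1$ is linear.
\item[(ii)] $M\ge2$ and $q^{M-1}\le(\log x)^{1-\delta}$, and $q$ is squarefree or some $G_i$ is linear.
\item[(iii)] $q^{M-1/D_{\min}}\le(\log x)^{1-\delta}$.
\end{enumerate}
The set $\cQ'$ contains every $q$ whose prime factors are all sufficiently large.
\end{thm}

As over the integers, a bounded number of large prime factors gives the full range.

\begin{thm}\label{thm:restricted}
In the setting of Theorem \ref{thm:primes}, count only those $p$ for which at least $MD+1$ primes exceeding $q$ divide $p+h$ exactly once. Then \eqref{eq:primes} holds uniformly for all $q\le(\log x)^K$ in $\cQ'$. For squarefree $q$ one may replace $MD+1$ by $2M$.
\end{thm}

For the function $A$, results of \cite{OA1,Hu} show that $\cQ$ and $\cQ'$ contain every modulus (subsection \ref{subsec:A}). Thus $A(p-1)$ is equidistributed uniformly for all $q\le(\log x)^K$. That subsection is the only place where we rely on results of the 2026 preprints.

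The three theorems are deduced from a statement about arbitrary multiplicative functions. Define the \textsf{bias} of such a function $f$ by
\[
\rho(f)=\frac1{\log L}\,\max_{\chi,t}\Big|\sum_{p\in\cP_3}\frac{f(p)\chi(p)p^{it}}p\Big|,
\]
where $|t|\le x^4$ and $\chi$ runs over the Dirichlet characters of modulus at most $\exp((\log L)^2)$.

\begin{thm}\label{thm:mean}
Fix $h\ne0$. Let $f,f_1$ be multiplicative functions of absolute value at most $1$, which may depend on $x$.
\begin{enumerate}
\item[(i)] There are absolute constants $c,\rho_0>0$ such that if $\rho(f)\le\rho$ and $1/\log x\le\rho\le\rho_0$, then
\[
\sum_{\substack{n\le x\\ n,\ n+h\text{ typical}}}f_1(n)f(n+h)\ll x\,\rho^{\,c\log\log x}.
\]
\item[(ii)] For each fixed $K$ there is $\rho_K>0$ such that if $\rho(f)\le\rho_K$, then
\[
\sum_{\substack{p\le x\\ p+h\text{ typical}}}f(p+h)\ll\frac x{(\log x)^K}.
\]
\end{enumerate}
\end{thm}

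Part (i) is the main new estimate. Part (ii) can also be approached through \cite[Theorem 12]{Hu}; we obtain both parts from one bilinear estimate, Proposition \ref{prop:II}.

The framework for that proposition comes from \cite{OA2,LWW,Li,Hu}. From these papers we take the passage to a determinant equation, the padding by auxiliary primes, the bilinear phase on the minor arcs, the removal of unbalanced lattices, and the use of high traces (the last going back to \cite{HR}). The division of frequencies on the major arcs follows Matom\"aki and Radziwi\l\l\ \cite{MR}. We add two things. First, we treat only one of the extracted primes as random, and the matrix Chernoff inequality then replaces the combinatorial analysis of closed walks. This allows the number of extracted primes to grow with $x$. Second, although this forces very wide major arcs, we estimate them with a loss independent of their width. As a result, a modest saving in $f$ suffices.

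\subsection*{Notation and conventions}
The letters $p,\ell$ denote primes, and $e(t)=\exp(2\pi it)$. In ranges of summation, $n\sim N$ means $N<n\le2N$. We write $\cS$ for the set of typical integers, $\omega_i(n)$ for the number of primes of $\cP_i$ dividing $n$, $P^+(n)$ for the largest prime factor, and $\tau,\tau_3$ for the divisor functions. Put $W=\exp(L^{1/2})$, and call an integer \textsf{rough} if it has no prime factor up to $W$. For a finitely supported sequence, $\widehat\beta(\chi,t)=\sum_k\beta(k)\chi(k)k^{it}$. Norms of matrices are $\ell^2$ operator norms. Implied constants may depend on whatever has been declared fixed, $x$ is large, and the exponent in $L^{O(1)}$ is absolute.

\section{Preliminary discussion: typical integers and functions of small bias}

We use freely the bounds for moments of divisor functions, the mean value theorem for Dirichlet polynomials, the large sieve, and standard sieve bounds; see \cite{IK}. Rankin's trick gives, for $y\ge10$,
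\begin{equation}\label{eq:rankin}
\sum_{k>E,\ P^+(k)\le y}\frac1k\ll(\log y)\exp\Big(-\frac{\log E}{\log y}\Big).
\end{equation}
By Perron's formula, for each $y$ there is a function $w_y$ with $\int|w_y|\ll L$ such that
\begin{equation}\label{eq:perron}
\one_{k\le y}=\int_{-x^2}^{x^2}k^{it}w_y(t)\,dt+O(1/x)\qquad(1\le k\le8x).
\end{equation}

\begin{lem}\label{lem:typ}
There are $O(xL^{-1/10})$ atypical $n\le2x$, and their reciprocal sum is $O(L^{9/10})$.
\end{lem}

\begin{proof}
We have $\one_{n\notin\cS}\le\sum_i15^{J-\omega_i(n)}$ and $\sum_{p\in\cP_i}1/p=\frac3{20}\log L+o(1)$. The usual upper bound for nonnegative multiplicative functions shows that $15^{-\omega_i(n)}$ has ordinary and logarithmic mean $O(L^{-0.14})$. Finally, $15^J\le L^{0.03}$.
\end{proof}

\begin{lem}\label{lem:bias}
Fix an independent family $\bg$. Let $f(n)=e(\br\cdot\bg(n)/q)$, where $\gcd(\br,q)=1$ and $q\le\exp((\log L)^2)$. Then $\rho(f)\ll q^{-1/(4D)}+L^{-2}$.
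\end{lem}

\begin{proof}
Put $G=\sum r_iG_i$, and write $e(G(v)/q)=\sum_{\psi\bmod q}c_\psi\psi(v)$ for units $v$. We first show that $c_\psi\ll q^{-1/(4D)}$.

Let $\mathfrak d$ be a nonzero maximal minor of the coefficient matrix of the $G_i'$. By Cramer's rule, a divisor of $q$ that divides all coefficients of $G'$ divides $\mathfrak d$. The Chinese remainder theorem factors $\phi(q)c_\psi$ into sums $\sum_{v\bmod\ell^k}\psi_\ell(v)e(aG(v)/\ell^k)$ with $\ell^k\parallel q$ and $\ell\nmid a$. For $k=1$, Weil's bound gives $O(\ell^{1/2})$. For $k\ge2$, put $j=\lfloor k/2\rfloor$, so that $\psi_\ell(1+\ell^{k-j}u)=e(a'u/\ell^j)$ for some $a'$. Replace $v$ by $v(1+\ell^{k-j}u)$ and average over $u$. This bounds the sum by the number of $v$ mod $\ell^k$ with $avG'(v)+a'\equiv0\pmod{\ell^j}$. By Konyagin's theorem \cite{Ko}, a primitive polynomial of degree at most $D$ has $O(m^{1-1/D})$ roots mod $m$. So every local sum is $O(\ell^{k(1-1/(3D))})$, and the bound for $c_\psi$ follows.

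Now let $\chi,t$ be as in the definition of the bias. The $\psi\chi$ are distinct characters to a common modulus at most $\exp(2(\log L)^2)$. The Vinogradov--Korobov zero-free region \cite[Chapter 9]{Mo} gives
\[
\sum_{p\in\cP_3}\psi\chi(p)p^{-1+it}\ll\exp(-L^{1/20}),
\]
except for the principal character and at most one other. For these two we use the trivial bound.
\end{proof}

Call a sequence $\beta$ supported on $k\sim N$ \textsf{$Z$-uniform} if $|\widehat\beta(\chi,t)|\le NZ^{-20}$ for all $|t|\le x^3$ and all $\chi$ of modulus at most $Z^{20}$. The next lemma raises the bias to the power $J$.

\begin{lem}\label{lem:factor}
Let $f,\rho$ be as in Theorem \ref{thm:mean}(i), with $\rho_0$ small enough, and put $Z=\rho^{-10^{-5}\log L}$. There are sequences $\beta,\gamma$, with $\beta,\gamma,\beta*\gamma$ all bounded by $1$, such that $f\one_\cS=\beta*\gamma$ at all but $O(x\exp(-L^{1/20}))$ integers up to $2x$. The sequence $\beta$ is supported on rough numbers in $(W,x^{1/5}]$, and its restriction to any range $k\sim N$ with $N\ge W$ is $Z$-uniform.
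\end{lem}

\begin{proof}
Let $\beta_0$ be the restriction of $f$ to the products of at least $J$ distinct primes of $\cP_3$, and let $\beta$ be its further restriction to $k\le x^{1/5}$. Let $\gamma$ be the restriction of $f$ to the $k$ with $\omega_1(k),\omega_2(k)\ge J$ and $\omega_3(k)=0$. The identity can fail only if the $\cP_3$-part of $n$ is not squarefree or exceeds $x^{1/5}$. Such $n$ are rare enough by \eqref{eq:rankin}.

Put $u_p=f(p)\chi(p)p^{-1+it}$ with $|t|\le x^4$. On the circle $|z|=1/\rho$ we have $\prod_{p\in\cP_3}(1+zu_p)\ll L$, so the coefficient of $z^j$ is $O(L\rho^j)$. Hence $\sum_k\beta_0(k)\chi(k)k^{-1+it}\ll L\rho^J$. Perron's formula, truncated at height $W$, now gives
\[
\sum_{k\le y}\beta_0(k)\chi(k)k^{it}\ll yL^2\rho^J\qquad(y\ge W,\ |t|\le x^3).
\]
This is $o(yZ^{-20})$ if $\rho_0$ is small.
\end{proof}

We shall also need a sampling inequality of the type introduced by Rudelson.

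\begin{lem}\label{lem:sample}
Let $T$ be a matrix with $n$ rows whose columns are partitioned into blocks $T_{p,\mathfrak l}$. Independently for each $p$, keep at most one of the blocks $T_{p,\mathfrak l}$, each being kept with probability at most $1/P$. With probability at least $1-n\exp(-L^2)$, the matrix $T'$ of kept columns satisfies
\[
\|T'\|^2\le8\|T\|^2/P+L^2\max_{p,\mathfrak l}\|T_{p,\mathfrak l}\|^2.
\]
\end{lem}

\begin{proof}
The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} concerns a sum of independent positive semidefinite $n\times n$ matrices, each of norm at most $\varrho$. If the expectation of the sum has norm at most $\mu$, then for $u\ge\mu$ the sum has norm at least $u$ with probability at most $n(\mathrm e\mu/u)^{u/\varrho}$. The matrix $T'T'^*$ is such a sum, with $\mu=\|T\|^2/P$ and $\varrho=\max\|T_{p,\mathfrak l}\|^2$. Take $u=8\mu+L^2\varrho$.
\end{proof}

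\section{Preparation for Theorem \ref{thm:mean}: a bilinear estimate and its major arcs}

\begin{prop}\label{prop:II}
There is an absolute constant $C_0$ with the following property. Fix $h\ne0$, and let $L^{C_0}\le Z\le\exp(10^{-5}(\log L)^2)$. Let $F=\beta*\gamma$, where $\beta,\gamma$ are bounded by $1$ and supported on $k\sim N$ and $k\sim N'$ respectively, and $X=NN'$ lies in $[x^{9/10},2x]$. Suppose that $\beta$ is $Z$-uniform and supported on rough numbers, and that either
\begin{enumerate}
\item[(a)] $W\le N\le x^{1/5}$, or
\item[(b)] $N,N'\ge x^{1/6}$ and $\gamma$ is also supported on rough numbers.
\end{enumerate}
Let $\alpha_1$ be supported on products $b\sim Y_0$ of $J$ distinct primes of $\cP_1$, let $\alpha_2$ be supported on primes $p\sim P$ of $\cP_2$, and let both be bounded by $1$. Then, for every $y$,
\[
\sum_{m\ge1}\Big|\sum_{b,p:\ bpm\le y}\alpha_1(b)\alpha_2(p)F(bpm+h)\Big|\ll X/Z.
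\]
\end{prop}

The proof occupies this section and the next. Put
\[
Y=Y_0P,\quad Q=\exp(L^{9/40}),\quad R=Z^5,\quad\eta=R/X,\quad I=\lfloor L^{1/10}\rfloor,\quad\Delta=\binom{I+J}J.
\]
We may assume that $\alpha_1,\alpha_2$ are nonzero. Then $Y_0\le\exp(JL^{1/5})$ and $\log\Delta=(10^{-3}+o(1))(\log L)^2$, so
\begin{equation}\label{eq:sizes}
\Delta\ge Z^{15},\qquad L^JZ\Delta Y_0=Q^{o(1)},\qquad Q=P^{o(1)},\qquad Y=W^{o(1)}.
\end{equation}
We take $C_0$ so large that every factor $L^{O(1)}$ below is at most $Z$.

\subsection{Reduction to a determinant equation}
By \eqref{eq:rankin} and Cauchy--Schwarz, we may delete from the support of $\gamma$ all integers whose $Q$-smooth part exceeds $x^{1/100}$. By \eqref{eq:perron}, we may remove the cutoff $y$ at the cost of a factor $L$; the uniformity of $\beta$ then persists for $|t|\le x^2$. Since $m\ll X/Y$, Cauchy--Schwarz reduces the proposition to
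\begin{equation}\label{eq:var}
\sum_m\Big|\sum_{b,p}\alpha_1(b)\alpha_2(p)F(bpm+h)\Big|^2\ll XYZ^{-3}.
\end{equation}

Expand the square, writing $a=bp$ and $a'=b'p'$. We have
\begin{equation}\label{eq:triv}
\sum_{a,m}|F(am+h)|^2\ll XL^{O(1)},
\end{equation}
and each $a$ shares a prime with $O(JY\exp(-L^{1/20}))$ values of $a'$. So the pairs with $(a,a')>1$ are negligible. Now colour the primes of $\cP_1\cup\cP_2$ blue or red, uniformly at random. For a coprime pair, $a$ is entirely blue and $a'$ entirely red with probability $4^{-J-1}\ge1/L$. It therefore suffices to bound, for each colouring, the contribution of such pairs by $O(XYZ^{-4})$.

For coprime $a,a'$, there is an $m$ with $k=a'm+h$ and $k'=am+h$ exactly when $a(k-h)=a'(k'-h)$. In that case $\log(ak/a'k')\ll1/X$. Put $\varpi(u)=\max(0,1-|u|/\eta)$. By \eqref{eq:triv}, inserting the weight $\varpi(\log(ak/a'k'))$ costs $O(XYL^{O(1)}/R)$, which is acceptable. Note that
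\begin{equation}\label{eq:window}
\varpi(u-u')=\frac1\eta\int_\R\one_{w<u\le w+\eta}\,\one_{w<u'\le w+\eta}\,dw.
\end{equation}

Let $\Maj_s$ be the set of $\theta\in\R/\Z$ within $Q/Y$ of a reduced fraction with denominator $s$. Let $\Maj$ be the union of the $\Maj_s$ with $s\le Q$, and let $\Min$ be its complement. The arcs are disjoint, and $|\Maj|\le2Q^3/Y$. For $\mathfrak B=\Maj$ and $\mathfrak B=\Min$, it remains to prove that
\begin{equation}\label{eq:goal}
S_{\mathfrak B}:=\sum_{a,a',k,k'}\alpha(a)\overline{\alpha'(a')}F(k)\overline{F(k')}\,\varpi\Big(\log\frac{ak}{a'k'}\Big)\int_{\mathfrak B}e\big(\theta(a(k-h)-a'(k'-h))\big)d\theta
\end{equation}
is $O(XYZ^{-4})$. Here, after renaming, $\alpha(bp)=\alpha_1(b)\alpha_2(p)$ lives on blue integers and $\alpha'(b'p')=\alpha_1'(b')\alpha_2'(p')$ on red ones.

\subsection{The major arcs}
For $\theta=r/s+\vartheta\in\Maj_s$, put
\[
c_\theta(n)=\sum_{ak=n}\alpha(a)e(-h\theta a)F(k)e(rak/s),\qquad C_\theta(t)=\sum_nc_\theta(n)n^{it}.
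\]
Thus $|c_\theta(n)|\le\tau_3(n)$, and $n\asymp XY$ on the support. Let $G_\theta(w)$ be the sum of $c_\theta(n)e(\vartheta n)$ over $w<\log n\le w+\eta$. By \eqref{eq:window}, Cauchy--Schwarz and symmetry, it suffices to bound $\eta^{-1}\int_\Maj\int|G_\theta(w)|^2\,dw\,d\theta$.

Put $\eta_1=1/(XQ^5)$, and compare $G_\theta(w)$ with
\[
\frac1{\eta_1}\int_w^{w+\eta}e(\vartheta\exp w')\sum_{w'<\log n\le w'+\eta_1}c_\theta(n)\,dw'.
\]
The weights given to $c_\theta(n)$ differ by $O(Q^{-4})$, except when $\log n$ is within $\eta_1$ of an endpoint, where they differ by $O(1)$. Cauchy--Schwarz and Plancherel's theorem therefore give
\[
\frac1\eta\int|G_\theta(w)|^2dw\ll\eta\int_\R|C_\theta(t)|^2\min\big(1,(\eta_1t)^{-2}\big)\,dt+\eta X^2Y^2Q^{-7}.
\]
A part of the last integral that is $O(X^2Y^2Q^{-4})$ for every $\theta$ is negligible, because $|\Maj|\le2Q^3/Y$. By the mean value theorem, this disposes of $|t|>T_*:=XQ^8$.

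Let $\cT$ be the set of $|t|\le T_*$ at which one of the $O(Q^2P)$ sums
\[
\sum_{p\le y',\ p\equiv v\ (\mathrm{mod}\ s)}\alpha_2(p)p^{it}\qquad(s\le Q,\ v\bmod s,\ y'\le2P)
\]
exceeds $PQ^{-10}$ in absolute value. For $t\notin\cT$, fix $b$ and the class of $p$ mod $s$ in $C_\theta(t)$. The sums over $p$ and $k$ then separate, and the first is $O(PQ^{-9})$ by partial summation. Applying the mean value theorem to the second, these $t$ contribute
\[
\ll(Y_0Q)^2(PQ^{-9})^2\,T_*XL^3=X^2Y^2Q^{-8}L^3.
\]
So it remains to show that
\begin{equation}\label{eq:exc}
\int_\cT\int_\Maj|C_\theta(t)|^2\,d\theta\,dt\ll X^2YZ^{-9}.
\end{equation}

Raise each sum over $p$ to the power $j=\lceil\log T_*/\log P\rceil\ll L^{3/4}$. The mean value theorem gives $|\cT|\ll Q^2P\,2^jj!\,Q^{20j}=x^{o(1)}$. Consequently, for any $1$-bounded $\gamma'$ supported on $k\sim N_0$, with $x^{1/7}\le N_0\le2x$,
\begin{equation}\label{eq:HM}
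\sum_{\substack{\chi\text{ primitive}\\ \operatorname{cond}\chi\le Q}}\int_\cT|\widehat{\gamma'}(\chi,t)|^2dt\ll N_0^2L.
\end{equation}
This is the Hal\'asz--Montgomery argument. Indeed, Weyl's method in residue classes gives
\[
\sum_{k\sim N_0}\chi\overline{\chi'}(k)k^{i(t-t')}\ll\frac{N_0\one_{\chi=\chi'}}{1+|t-t'|}+N_0^{1-c_1}
\]
with an absolute $c_1>0$, and \eqref{eq:HM} follows by duality and Schur's test.

Write the argument of $\gamma$ as $k_0k_1$, where $k_0\le x^{1/100}$ is its $Q$-smooth part, and put $\gamma_{k_0}(k_1)=\gamma(k_0k_1)$. Let $C_{\theta,k_0}$ be the corresponding part of $C_\theta$. Both $k_1$ and the argument of $\beta$ are prime to $s$. So, with $g(\chi,n)=\sum_{v\bmod s}\overline\chi(v)e(nv/s)$,
\[
C_{\theta,k_0}(t)=\frac{k_0^{it}}{\phi(s)}\sum_{\chi\bmod s}\chi(r)\widehat\beta(\chi,t)\widehat{\gamma_{k_0}}(\chi,t)\sum_a\alpha(a)a^{it}g(\chi,ak_0)e(-h\theta a).
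\]
Here $g(\chi,ak_0)=0$ unless $\operatorname{cond}\chi$ divides $s/(k_0,s)$. Moreover $\sum_{a\le4Y}|g(\chi,ak_0)|^2\ll Y(k_0,s)\phi(s)$ by orthogonality. We apply Minkowski's inequality to the sum over $\chi$, and then Parseval's identity on the whole circle to the sum over $a$. This gives
\begin{equation}\label{eq:arc}
\int_{\Maj_s}|C_{\theta,k_0}(t)|^2d\theta\ll\frac{Y(k_0,s)}{\phi(s)}\Big(\sum_{\substack{\chi\text{ primitive}\\ \operatorname{cond}\chi\mid s/(k_0,s)}}|\widehat\beta(\chi,t)\widehat{\gamma_{k_0}}(\chi,t)|\Big)^2.
\end{equation}

Split the last sum at conductor $Z^{12}$, and apply Cauchy--Schwarz to each part. For the small conductors, $\sum|\widehat\beta|^2\le N^2Z^{-16}$ by uniformity. For the large ones, $\sum|\widehat\beta|^2\ll N^2$ by orthogonality mod $s$. Also, a given $\chi$ receives total weight
\[
\sum_{\substack{s\le Q\\ \operatorname{cond}\chi\mid s/(k_0,s)}}\frac{(k_0,s)}{\phi(s)}\ll\frac{\tau(k_0)L^2}{\operatorname{cond}\chi}.
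\]
Both parts thus gain a factor $Z^{-12}$. Summing \eqref{eq:arc} over $s$ and using \eqref{eq:HM}, we get
\[
\int_\cT\int_\Maj|C_{\theta,k_0}(t)|^2\,d\theta\,dt\ll\frac{\tau(k_0)}{k_0^2}X^2YL^3Z^{-12}.
\]
Minkowski's inequality in $k_0$ now proves \eqref{eq:exc}, and with it the bound for $S_\Maj$.

\section{The minor arcs: completing the proof of Proposition \ref{prop:II}}

From now on we use no cancellation in $\beta$ or $\gamma$. Call their two variables $u\sim U$ and $v\sim V$, where $UV=X$. In case (a) let $v$ be the variable of $\beta$, and in case (b) arrange that $U\le V$. In both cases $v$ is rough, $V\ge W$ and $U\ge x^{1/6}$.

Write $k=uv'$, $k'=u'v$ and $t=auv'-a'u'v$ in \eqref{eq:goal}. Then
\[
S_\Min=\sum\alpha_1(b)\overline{\alpha_1'(b')}\,\Phi(p,u,v)\Psi(p',u',v')\,\varpi\Big(\log\frac{au}v-\log\frac{a'u'}{v'}\Big)\kappa\big(t-h(a-a')\big),
\]
where $|\Phi|,|\Psi|\le1$ and
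\begin{equation}\label{eq:kappa}
\kappa(n)=\int_\Min e(\theta n)\,d\theta=\one_{n=0}+O(Q^3/Y).
\end{equation}
All nonzero terms have $t\ll RY$.

\subsection{Removing irregular triples}
Call $(p,u,v)$ \textsf{irregular} if there is a nonzero $(w_1,w_2)\in\Z^2$ with
\begin{equation}\label{eq:irr}
|w_1|\le UP^{1/5},\qquad|puw_2-vw_1|\le P^{1/5}.
\end{equation}
A regular triple has $(pu,v)=1$: a common factor exceeds $W$, and dividing $(pu,v)$ by it gives a solution of \eqref{eq:irr}. We show that the terms involving an irregular triple are negligible. By symmetry, consider the unprimed triple.

Any solution of \eqref{eq:irr} has $w_1w_2\ne0$. Sum over $j=puw_2-vw_1$ and $n=vw_1$, and count factorizations by $\tau(|n|)\tau_3(|n+j|)$. This shows that there are at most $XP^{2/5+o(1)}$ irregular triples.

The terms with $t=0$ number $O(XYL^8)$. Since $a\ne a'$, they contribute at most $XP^{o(1)}$. If $t\ne0$, then $(au,v)$ is primitive, because a common factor would exceed $W$ and divide $t$. Since $v'\sim V$, the vector $(a'u',v')$ is then determined by $a,u,v,t$, and it leaves $P^{o(1)}$ choices for $a'$. Hence, for each irregular triple, the error term in \eqref{eq:kappa} contributes at most $P^{o(1)}$.

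Finally, suppose that $t=h(a-a')$. Primitivity and $|w_1|<pu$ give $j\ne0$. The integer $j'=bw_1v'-a'u'w_2$ satisfies
\[
puj'=w_1t-a'u'j.
\]
Therefore $j'\ll Y_0P^{1/5}$, and $p'$ divides $uj'-hbw_1$. This last integer is nonzero, since otherwise $hbj=u(hbpw_2-vj')$, whereas $0<|hbj|<u$. So each choice of $b,b',j'$ leaves $O(L)$ choices of $p'$, and these data determine the term. Altogether the irregular terms contribute at most $XP^{3/5+o(1)}$. We may thus assume that $\Phi$ and $\Psi$ vanish on irregular triples.

\subsection{Padding}
Let $\sigma=\sum_{\ell\in\cP_1}1/\ell$. The sum of $1/d$ over products $d$ of $I$ distinct primes of $\cP_1$ with $(d,bb')=1$ is $(1+o(1))\sigma^I/I!$, uniformly in $b,b'$. We insert this sum, divided by its value, into each term of $S_\Min$, and split it into at most $L$ ranges $d\sim E$. This gives
\begin{equation}\label{eq:pad}
S_\Min=\frac{I!}{\sigma^I}\sum_E\frac{S_E}E,
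\end{equation}
where $S_E$ has the following shape.

A \textsf{tag} is a product $B\in(EY_0,4EY_0]$ of $I+J$ distinct primes of $\cP_1$. Tags $B,B'$ are \textsf{adjacent} if $d=(B,B')$ has $I$ prime factors, $d\sim E$, and $B/d,B'/d\sim Y_0$. To a term of $S_E$ we attach the adjacent tags $B=db$, $B'=db'$ and the primitive vectors
\[
z=(Bpu,v),\qquad z'=(B'p'u',v').
\]
Since $\det(z,z')=dt$, the term equals $\Phi\Psi\,\varpi(\log(z_1/z_2)-\log(z_1'/z_2'))$ times
\begin{equation}\label{eq:entry}
c(B,B')\,\kappa\Big(\frac{\det(z,z')-h(Bp-B'p')}{(B,B')}\Big),
\end{equation}
where $|c(B,B')|\le2$. We set \eqref{eq:entry} equal to zero for nonadjacent tags.

Let $T_w$ be the matrix with entries \eqref{eq:entry} whose rows are the $(z,B,p)$ with $B$ a tag, $p$ blue, $(p,u,v)$ regular and $w<\log(z_1/z_2)\le w+\eta$. Its columns are defined likewise, with $p'$ red. By \eqref{eq:window}, $S_E=\eta^{-1}\int\Phi_w^{\mathsf t}T_w\Psi_w\,dw$, where $\Phi_w,\Psi_w$ list the values of $\Phi,\Psi$ on the rows and columns. There are $O(EY_0\sigma^{I+J}/(I+J)!)$ tags, so
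\[
\frac1\eta\int\|\Phi_w\|\,\|\Psi_w\|\,dw\ll EXY\frac{\sigma^{I+J}}{(I+J)!}.
\]

\begin{lem}\label{lem:windows}
Each $T_w$ has at most $\exp(O(L^{2/5}))$ rows and columns. Outside a set of $w$ of measure at most $\eta X/W$, we have $\|T_w\|\ll L^2(R\Delta)^{1/2}$.
\end{lem}

Granting the lemma, the exceptional $w$ contribute $O(X)$ to \eqref{eq:pad}. Since $\sigma^J/J!\le\exp\sigma\le L$, we obtain from \eqref{eq:sizes}
\[
S_\Min\ll X+XYL^3(R\Delta)^{1/2}\frac{\sigma^J}{J!\,\Delta}\ll X+XYL^4(R/\Delta)^{1/2}\ll XYZ^{-4}.
\]
This proves Proposition \ref{prop:II}, subject to Lemma \ref{lem:windows}. We first prove the norm bound in a random model.

\subsection{A random model}
Let $H=\lceil100REY\rceil$. For $0\le\zeta\le1$, put
\[
\Omega=\{(m_1,m_2)\in\R^2:|m_2|\le H,\ |m_1+\zeta m_2|\le17\}.
\]
Let $\xi=(\xi_\ell)$ assign a vector $\xi_\ell\in\F_\ell^2$ to each $\ell\in\cP_1\cup\cP_2$. We say that $\ell$ \textsf{hits} a primitive $z\in\Z^2$ if $\xi_\ell\ne0$ and $\xi_\ell\cdot z=0$. A \textsf{site} is a pair $(z,B)$, with $z\in\Omega$ primitive and $B$ a tag, such that every prime of $B$ hits $z$ and
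\begin{equation}\label{eq:site}
(\Z z+B\Z^2)\cap P^{-9/10}\Omega=\{0\}.
\end{equation}
Let $T^\circ$ be the matrix with entries \eqref{eq:entry} whose rows are the $(z,B,p)$ with $(z,B)$ a site and $p\sim P$ any blue prime of $\cP_2$. Its columns are defined likewise, with red primes. Let $T(\zeta,\xi)$ be the submatrix on which $p$ hits $z$ and $p'$ hits $z'$. For given $\zeta$, the number of rows or columns that can occur for some $\xi$, and all the products $Bp$, are at most $\cN=\exp(O(L^{2/5}))$.

\begin{lem}\label{lem:model}
Fix $\zeta$ and arbitrary $\xi_\ell$ for $\ell\in\cP_1$. Let the $\xi_p$ with $p\in\cP_2$ be independent, and suppose that $p$ hits any given primitive vector with probability at most $1/p$. Then, with probability at least $1-\exp(-L^2/2)$,
\[
\|T(\zeta,\xi)\|\le\lambda:=CL^2(R\Delta)^{1/2},
\]
where $C$ is a suitable constant.
\end{lem}

\begin{proof}
The matrix $T^\circ$ is not random. Group its columns according to $p'$ and the line spanned by $z'$ mod $p'$, and group its rows in the same way. A \textsf{strip} is the submatrix formed by one group of columns or one group of rows. A \textsf{cell} is the intersection of a row strip and a column strip. We claim that
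\begin{equation}\label{eq:three}
\|T^\circ\|\le P,\qquad\|\text{strip}\|^2\ll R\Delta P,\qquad\|\text{cell}\|\ll1.
\end{equation}

These bounds suffice. Passing to $T(\zeta,\xi)$ keeps at most one group for each prime. First expose the blue primes, and apply Lemma \ref{lem:sample} to the rows of $T^\circ$ and to the rows of each column strip. The squared norm of the whole matrix becomes $O(L^2R\Delta P)$, and that of each column strip becomes $O(R\Delta+L^2)$. Then expose the red primes and apply the lemma to the columns. The result is $\|T(\zeta,\xi)\|^2\ll L^4R\Delta$, with failure probability $O(\cN^2\exp(-L^2))$.

\textit{The lattices.} For $d$ dividing the tag of a site, let $\Lambda_d$ be the lattice of $w\in\Z^2$ with $\xi_\ell\cdot w=0$ for all $\ell\mid d$. It has covolume $d$, and $\Lambda_B=\Z z+B\Z^2$ for a site $(z,B)$. Suppose that $B=db$ with $b\sim Y_0$. Then $b\Lambda_d\subset\Lambda_B$, so by \eqref{eq:site} the first minimum of $\Lambda_d$ with respect to $\Omega$ is at least $P^{-9/10}/(2Y_0)$. By Minkowski's second theorem, $\Lambda_d$ has a basis in which the points of $\Omega$ have coordinates $|n_i|\le Y_i$, where
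\begin{equation}\label{eq:box}
Y_1Y_2\asymp RY,\qquad Y_1,Y_2\gg P^{1/10}.
\end{equation}

\textit{Bounding $\|T^\circ\|$.} Fix $b=B/d$ and $b'=B'/d$, in $O(Y_0^2)$ ways. The corresponding part of $T^\circ$ is a direct sum over $d$, so we fix $d$ too. In the coordinates \eqref{eq:box}, $\det(z,z')/d=\pm(n_1n_2'-n_2n_1')$.

Let $\theta\in\Min$. By Dirichlet's theorem, $|\theta-r/s|\le1/s^2$ for a reduced fraction with $Q<s\le Y/Q$. As $n_1$ runs over an interval of length $s/2$, the points $\theta n_1$ are $1/(2s)$-spaced mod $1$. By the large sieve, the matrix $(e(\theta n_1n_2'))$ has squared norm
\[
\ll(Y_1/s+1)(Y_2+s)\ll RY/Q.
\]
The matrix $(e(\theta\det(z,z')/d))$ is a submatrix of a tensor product of two such matrices, so its norm is $O(RY/Q)$.

Test the part of $T^\circ$ under consideration against vectors $\Phi(z,p)$ and $\Psi(z',p')$. The result is
\[
\ll\frac{RY}Q\int_0^1\Big\|\sum_p\Phi(\cdot,p)e(-h\theta bp)\Big\|\,\Big\|\sum_{p'}\Psi(\cdot,p')e(h\theta b'p')\Big\|\,d\theta\le\frac{RY}Q\|\Phi\|\,\|\Psi\|
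\]
by Parseval. Hence $\|T^\circ\|\ll RY_0^3P/Q=o(P)$.

\textit{Bounding strips and cells.} Split $T^\circ$ into two parts according to \eqref{eq:kappa}. The second part has entries of size at most $P^{-1+o(1)}$, and at most $P^{2+o(1)}$ nonzero entries in any row or column. Within a cell it has at most $P^{o(1)}$ nonzero entries in any row or column. Indeed, there are $O(\Delta Y_0)$ tags $B'$ adjacent to a given $B$. For each of them $z'$ lies in a lattice of covolume $B'p'\ge EY$, and such a lattice has $O(R)$ primitive points in $\Omega$. By Schur's test, the second part satisfies the last two bounds of \eqref{eq:three}.

The first part has bounded entries and is supported on the solutions of
\begin{equation}\label{eq:det}
\det(z,z')=h(Bp-B'p').
\end{equation}
By Schur's test and symmetry, it is enough to prove the following two facts about it.

\textit{A row has at most one nonzero entry in each group of columns.} Suppose that the row $(z,B,p)$ meets the columns $(z',B',p')$ and $(z'',B'',p')$ of one group. By \eqref{eq:det},
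\[
\det(z,z')\equiv\det(z,z'')\equiv hBp\not\equiv0\pmod{p'}.
\]
Since $z',z''$ span the same line mod $p'$, they are congruent mod $p'$. Put $b_1=B/(B,B')$ and $b_2=B/(B,B'')$. Then $b_1z'$ and $b_2z''$ lie in $\Lambda_B$, and hence so does $b_1b_2(z'-z'')/p'$. This vector also lies in $(8Y_0^2/P)\Omega$, so it vanishes by \eqref{eq:site}. Thus $z'=z''$, and then $B'=B''$ by \eqref{eq:det}.

\textit{A column has $O(R\Delta P)$ nonzero entries.} Given the column $(z',B',p')$, choose $d$ and $b$ in $O(\Delta Y_0)$ ways, and put $B=db$. For each $\ell\mid b$, the vector $z$ lies on a prescribed line mod $\ell$ and satisfies $\det(z,z')\equiv-hB'p'\not\equiv0\pmod\ell$. So $z$ is determined mod $b$, and lies in a single coset of $b\Lambda_d$ in $\Lambda_d$. By \eqref{eq:box} there are $O(RY/Y_0^2)$ such $z$, and each determines $p$ through \eqref{eq:det}. The total is $O(R\Delta P)$, which completes the proof of \eqref{eq:three}.
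\end{proof}

\subsection{Return to the integers: proof of Lemma \ref{lem:windows}}
Put $U_1=EYU$. An \textsf{anchor} is a primitive vector $(u_0,v_0)$ with $U_1<u_0\le16U_1$ and $v_0\sim V$. Every vector indexing some $T_w$ is an anchor. Given an anchor, define $u_1,v_1$ by $u_0v_1-u_1v_0=1$ and $0\le u_1<u_0$. Let $\xi$ be the system of reductions of $(u_0,u_1)$, and let $\zeta\in[0,1]$ be within $1/H$ of $u_1/u_0$.

We claim that if $w<\log(u_0/v_0)\le w+\eta$, then $T_w$ is a submatrix of $T(\zeta,\xi)$. Write a vector indexing $T_w$ as $z=m_1(u_0,v_0)+m_2(u_1,v_1)$. This change of coordinates preserves determinants and primitivity. We have $|m_2|\le32U_1V\eta\le H$ and $z_1=m_1u_0+m_2u_1$. Hence $(m_1,m_2)\in\Omega$, and a prime hits $(m_1,m_2)$ exactly when it divides $z_1$.

It remains to check \eqref{eq:site}. In the original coordinates, a vector violating it has the form $(Bw_1,w_2)$. Its first coordinate is $O(U_1P^{-9/10})$, and its determinant with $z$ is $O(HP^{-9/10})$. Thus $w_1\ll UP^{1/10}$ and $puw_2-vw_1\ll RP^{1/10}$, contrary to regularity. This proves the claim, and with it the first assertion of the lemma.

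Let $\nu=\lceil L^{1/2}\rceil$ and $\Theta(\zeta,\xi)=\operatorname{tr}\big(T(\zeta,\xi)T(\zeta,\xi)^*\big)^\nu$. Suppose that all the $\xi_\ell$ are independent and satisfy the hypothesis of Lemma \ref{lem:model}. Then
\[
\mathbb E\,\Theta\le\cN\big(\lambda^{2\nu}+\exp(-L^2/2)(2\cN)^{2\nu}\big)\le2\cN\lambda^{2\nu}.
\]
For fixed $\zeta$, expanding the trace expresses $\Theta$ as a sum of at most $\cN^{2\nu}$ terms. Each is a constant of size at most $2^{2\nu}$ times the indicator of a congruence condition on $(u_0,u_1)$, to a modulus at most $\cN^{2\nu}$. Note that $(2\cN)^{2\nu}=x^{o(1)}$. We now cover the anchors by families in which such conditions have their expected frequency, up to an error $O(x^{-1/7})$.

In case (a), fix $(v_0,v_1)$, where $0<v_1\le v_0$, and take $\zeta=v_1/v_0$. The solutions $(u_0,u_1)$ of $u_0v_1-u_1v_0=1$ with $U_1<u_0\le16U_1$ form a progression with difference $(v_0,v_1)$ and length $\asymp U_1/V\ge x^{1/2}$. The matching model takes each $\xi_\ell$ uniformly on an affine line that misses the origin. These families have total size $O(U_1V)$.

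In case (b), fix a multiple $\zeta$ of $1/H$. Take all integer points with $U_1<u_0\le16U_1$ and $\zeta\le u_1/u_0<\zeta+1/H$. This convex region has area $\asymp U_1^2/H$ and perimeter $O(U_1)$, where $U_1\ge x^{1/6}$. The matching model takes each $\xi_\ell$ uniformly in $\F_\ell^2$. Since $u_1v_0\equiv-1\pmod{u_0}$, each point comes from at most $V/U_1+1$ anchors. Counted with this multiplicity, the families have total size $O(U_1V+U_1^2)$.

Both models satisfy the hypothesis of Lemma \ref{lem:model}. So the mean of $\Theta$ over each family is at most $3\cN\lambda^{2\nu}$. In both cases the total size is at most $X\exp(O(L^{2/5}))$; in case (b) this uses $U\le V$. By Markov's inequality, the number of anchors with $\|T(\zeta,\xi)\|>3\lambda$ is at most $X\exp(O(L^{2/5}))\,3^{-2\nu}\le X/W$. Each anchor satisfies $w<\log(u_0/v_0)\le w+\eta$ for a set of $w$ of measure $\eta$. This proves Lemma \ref{lem:windows}, and hence Proposition \ref{prop:II}. \qed

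\section{Correlations of multiplicative functions: Proof of Theorem \ref{thm:mean}}

Let $f_1$ be multiplicative and bounded by $1$. Put
\[
\Gamma(m)=f_1(m)\,\one_{\omega_2(m)\ge J-1}\,\one_{\omega_3(m)\ge J}\binom{\omega_1(m)+J}J^{-1}(\omega_2(m)+1)^{-1}.
\]
Let $b$ run over products of $J$ distinct primes of $\cP_1$, and $p$ over $\cP_2$. We have Ramar\'e's identity
\[
f_1(n)\one_\cS(n)=\sum_{n=bpm}f_1(b)f_1(p)\Gamma(m),
\]
unless $n$ is divisible by the square of a prime of $\cP_1\cup\cP_2$. There are $O(x\exp(-L^{1/20}))$ such $n\le2x$, and both sides are always bounded by $1$. Splitting $b$ and $p$ dyadically, we deduce that for every $F$ as in Proposition \ref{prop:II} and every $y\le2x$,
\begin{equation}\label{eq:II}
\sum_{n\le y}f_1(n)\one_\cS(n)F(n\pm h)\ll xL^2/Z.
\end{equation}

\textit{Proof of (i).} Take $Z,\beta,\gamma$ from Lemma \ref{lem:factor}. If $\rho_0$ is small, then $Z$ lies in the range of Proposition \ref{prop:II}. Split $\beta*\gamma$ into $O(L^2)$ dyadic pieces. Those with $X<x^{9/10}$ are negligible, and the rest fall under case (a). By \eqref{eq:II}, the correlation is $O(xL^4/Z)=O(xZ^{-1/2})$, as required.

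\textit{Proof of (ii).} Apply Lemma \ref{lem:factor} with $\rho=\rho_K$. Then $Z$ is a fixed power of $L$, as large as we please. By partial summation, it suffices to prove for $y\le x$ that
\begin{equation}\label{eq:Lambda}
\sum_{k\le y}\Lambda(k)\,(f\one_\cS)(k+h)\ll xL^{O(1)}/Z.
\end{equation}
We may restrict to rough $k>x_0:=x^{1/5}$. For these we use Vaughan's identity
\[
\Lambda=\mu_{\le x_0}*\log-\mu_{\le x_0}*\Lambda_{\le x_0}*1+\mu_{>x_0}*(\Lambda_{>x_0}*1),
\]
in which all variables are then rough.

In the last term, $\Lambda_{>x_0}*1$ is $O(L)$. The dyadic pieces of $\mu_{>x_0}\one_{\rm rough}$ are $Z$-uniform. Indeed, the Vinogradov--Korobov region and Siegel's theorem save any fixed power of $L$ in the sums $\sum\mu(k)\chi(k)k^{it}$ of length at least $x^{1/10}$, for the relevant $\chi,t$. Also $\mu\one_{\rm rough}$ is the convolution of $\mu$ with the indicator of the $W$-smooth numbers, and smooth factors above $x^{1/20}$ are negligible by \eqref{eq:rankin}. So \eqref{eq:II}, in case (b), handles this term.

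The first two terms have the form $\one_{\rm rough}(k)\sum_{d\mid k}(\lambda_d+\lambda_d'\log k)$, with $d\le x^{2/5}$ rough and $\lambda_d,\lambda_d'\ll L$. Replace $\one_{\rm rough}$ by an upper bound sieve of level $x^{1/20}$ with weights bounded by $1$. By the fundamental lemma and Cauchy--Schwarz, this costs $O(x\exp(-L^{1/4}))$. Next replace $f\one_\cS$ by the convolution of Lemma \ref{lem:factor}. After partial summation, \eqref{eq:perron} and a dyadic decomposition, we must show that
\[
\sum_{d\le x^{9/20}}\Big|\sum_{k_1k_2\equiv h\ (\mathrm{mod}\ d)}\beta(k_1)\gamma(k_2)(k_1k_2)^{it}\Big|\ll xL^{O(1)}/Z,
\]
for $|t|\le x^2$ and $\beta,\gamma$ as in case (a).

This is the usual Bombieri--Vinogradov argument. The factor $(d,h)$ must divide $k_2$; remove it and expand in characters. By the large sieve, the conductors exceeding $Z$ contribute
\[
\ll L^{O(1)}\big(x/Z+x/W^{1/2}+x^{19/20}\big).
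\]
A character of conductor at most $Z$, principal or not, has $\widehat\beta(\chi,t)\ll N(Z^{-20}+L/W)$. Here the second term accounts for the rough $k_1$ that are not prime to $d$. These characters contribute $O(xL^{O(1)}Z^{-18})$, which proves \eqref{eq:Lambda}. \qed

\section{Joint equidistribution at consecutive integers: Proof of Theorem \ref{thm:pairs}}

By orthogonality, the count in the theorem is
\[
\frac1{q^M}\sum_{\br,\br^*\bmod q}e\Big(-\frac{\br\cdot\bb+\br^*\cdot\bb^*}q\Big)\sum_{\substack{n\le x\\ n,\,n+h\in\cS}}e\Big(\frac{\br\cdot\bg(n)}q\Big)e\Big(\frac{\br^*\cdot\bg^*(n+h)}q\Big).
\]
By Lemma \ref{lem:typ}, the inner sum at the zero frequency is $(1+o(1))x$. We must show that the absolute values of the other inner sums total $o(x)$.

Let $q'$ be the larger of the least common denominators of $\br/q$ and $\br^*/q$. At most $2(q')^{M+1}$ frequencies have a given value of $q'$. Let $Q_0$ be a large constant depending on the families.

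If $q'>Q_0$, Lemma \ref{lem:bias} shows that one of the two multiplicative functions has bias at most $\max((q')^{-1/(5D)},1/L)\le\rho_0$. Here $D$ is the largest degree in either family. We apply Theorem \ref{thm:mean}(i), with the shift $h$ or $-h$. Calling its constant $c_2$, these frequencies contribute
\[
\ll x\sum_{Q_0<q'\le q}(q')^{M+1}\Big((q')^{-c_2\log L/(5D)}+L^{-c_2\log L}\Big)=o(x),
\]
provided that $q\le L^{c\log L}$ with $c=\min(1,c_2)/(2M+4)$.

The nonzero frequencies with $q'\le Q_0$ come from a fixed finite list. Each has a common denominator dividing $q$, and $\cQ$ is closed under taking divisors. So each inner sum is $o(x)$ when extended to all $n\le x$, and by Lemma \ref{lem:typ} it is $o(x)$ as it stands. This proves the asymptotic formula.

If all prime factors of $q$ exceed $Q_0$, there are no frequencies of the second kind. The formula then holds without the assumption $q\in\cQ$, and Lemma \ref{lem:typ} shows that $q\in\cQ$. \qed

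\subsection{Necessity of a restriction on the inputs}\label{subsec:nec}
Let $\bg$ be defined by $T-1$ and $(T-1)^2$. As observed in \cite[\S4.1]{SR}, the primes $n\equiv1\pmod q$ put $\gg x/(qL)$ values of $\bg(n)$ in a single class. So Theorem \ref{thm:pairs} would be false without the word ``typical'', already for primes $q$ near $L^{1+\delta}$.

The same is to be expected for $(A(n),A(n+1))$. If $p$ and $2p+1$ are prime, then $n=2p$ satisfies $2A(n)-A(n+1)=3$. The Hardy--Littlewood conjecture would therefore put $\gg x/(qL^2)$ inputs in some class, which is too many once $q>L^{2+\delta}$.

\section{Joint equidistribution along shifted primes: Proofs of Theorems \ref{thm:primes} and \ref{thm:restricted}}

We begin with the atypical $n=p+h$ satisfying $\bg(n)\equiv\bb\pmod q$. Put $z=x^{1/\log L}$. By standard bounds for smooth numbers, the $n\le2x$ with $P^+(n)\le z$ or $P^+(n)^2\mid n$ number $O(x/L^C)$ for every fixed $C$. We discard them and write $n=m'p_1$, with $p_1=P^+(n)>z$.

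Given $m'$ and a unit $v_1$ mod $q$, the upper bound sieve gives
\begin{equation}\label{eq:sieve}
\#\{z<p_1\le2x/m':p_1\equiv v_1\ (\mathrm{mod}\ q),\ m'p_1-h\text{ prime}\}\le\frac x{m'qL^{2-o(1)}}.
\end{equation}
Let $\mathcal V_N(q)$ be the maximum, over $w_1,\dots,w_M$, of the number of $N$-tuples of units mod $q$ with $\sum_{j\le N}G_i(v_j)\equiv w_i\pmod q$ for all $i$. Singha Roy's estimates \cite[Proposition 3.2 and (6.2)]{SR} give, for $q\le L^K$,
\begin{equation}\label{eq:V}
\mathcal V_N(q)\le\phi(q)^Nq^{-M}L^{o(1)}
\end{equation}
when $N=MD+1$, and also when $N=2M$ and $q$ is squarefree. Fix such an $N$.

\textit{Inputs with many large prime factors.} Suppose that at least $N$ primes exceeding $q$ divide $n$ exactly once. Then $m'=mp_2\cdots p_N$ with $p_j>q$, where $m,p_1,\dots,p_N$ are pairwise coprime. The integer $m$ is atypical, since it divides $n$. Given $m$, there are at most $\mathcal V_N(q)$ possibilities for $(p_1,\dots,p_N)$ mod $q$. By Brun--Titchmarsh, the primes of $(q,2x]$ in one class mod $q$ have reciprocal sum $O(\log L/\phi(q))$. So \eqref{eq:sieve}, \eqref{eq:V} and Lemma \ref{lem:typ} bound the number of these atypical $n$ by
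\begin{equation}\label{eq:many}
\frac x{q^ML^{2-o(1)}}\sum_{m\le2x,\ m\notin\cS}\frac1m\le\frac{\pi(x)}{q^ML^{1/10-o(1)}}.
\end{equation}
The same argument with $q=N=1$ shows that $p+h$ is typical for all but $o(\pi(x))$ primes $p\le x$.

\textit{Inputs with few large prime factors.} Otherwise, $m'$ is the product of a $q$-smooth number, a squarefull number and at most $N$ primes. The reciprocal sum of such $m'$ is $L^{o(1)}$. By \eqref{eq:sieve}, the number of these $n$ is at most
\begin{equation}\label{eq:few}
\frac{\mathcal V_1(q)}q\cdot\frac{\pi(x)}{L^{1-o(1)}}.
\end{equation}
As in \cite[\S4]{SR}, we have $\mathcal V_1(q)\le L^{o(1)}$ if $q$ is squarefree or some $G_i$ is linear. In general, $\mathcal V_1(q)\ll q^{1-1/D_{\min}}$ by Konyagin's theorem. Thus \eqref{eq:few} is $o(\pi(x)/q^M)$ in each of the cases (i)--(iii).

\textit{Typical inputs.} Expand the congruences in additive characters, as in the last section. Apply Theorem \ref{thm:mean}(ii) with $KM+2$ in place of $K$. By Lemma \ref{lem:bias}, each frequency whose denominator exceeds a constant $Q_0$ contributes $O(xL^{-KM-2})$, and there are at most $L^{KM}$ frequencies. The remaining nonzero frequencies come from a fixed finite list, and each contributes $o(\pi(x))$ because $q\in\cQ'$. Hence
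\begin{equation}\label{eq:main}
\#\{p\le x:p+h\in\cS,\ \bg(p+h)\equiv\bb\ (\mathrm{mod}\ q)\}\sim\pi(x)/q^M.
\end{equation}
As before, this argument with $K=1$ shows that $q\in\cQ'$ whenever all prime factors of $q$ are large.

Theorem \ref{thm:primes} follows from \eqref{eq:many}, \eqref{eq:few} and \eqref{eq:main}. A typical $n$ satisfies the restriction in Theorem \ref{thm:restricted} unless it is divisible by the square of a prime of $\cP_3$, and such $n$ are negligible. So Theorem \ref{thm:restricted} follows from \eqref{eq:many} and \eqref{eq:main}. \qed

\subsection{The admissible moduli for the Alladi--Erd\H os function}\label{subsec:A}
We quote two results about multiplicative functions bounded by $1$.

By \cite[Theorem 1.2]{OA1}, $f_1(n)f_2(n+h)$ has mean value zero provided that one of the two functions, say $f$, satisfies
\[
\inf_{|t|\le x}\sum_{p\le x}\frac{1-\operatorname{Re}f(p)\chi(p)p^{it}}p\to\infty
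\]
for each fixed $\chi$. By \cite[Theorem 3]{Hu}, there is an absolute constant $B_0$ such that, with $w=L^{B_0}$ and for every $f$,
\begin{equation}\label{eq:Hughes}
\sum_{p\le x}f(p+h)\log p=\prod_{\ell\le w}\frac\ell{\ell-1}\sum_{\substack{n\le x\\ \ell\mid n\Rightarrow\ell>w}}f(n+h)+o(x).
\end{equation}

Fix $q$ and $r\not\equiv0\pmod q$, and let $f(n)=e(rA(n)/q)$. Let $k$ be a fixed multiple of $q$. Then $f(p)=e(r/q)\ne1$ for $p\equiv1\pmod k$, and uniformly for $|t|\le x$,
\begin{equation}\label{eq:dist}
\sum_{\substack{p\in\cP_3\\ p\equiv1\ (\mathrm{mod}\ k)}}\frac{1-\operatorname{Re}f(p)p^{it}}p=\frac1{\phi(k)}\int_{L^{3/4}}^{L^{9/10}}\big(1-\cos(2\pi r/q+tu)\big)\frac{du}u+o(1)\gg\log L.
\end{equation}
Indeed, the bracket is bounded below while $|t|u$ is small, and the cosine contributes $O(1)$ on the remaining range. The first quoted result now shows that $(A(n),A(n+h))$ is jointly equidistributed to every modulus.

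For shifted primes, we detect the sifting condition in \eqref{eq:Hughes} by the fundamental lemma at level $w^s$, with $s$ large and fixed. The error is $O(x\exp(-s))$. It then suffices to show that $f$ sums to $O(xL^{-c_3}/\phi(d))$ over the class $h$ mod $d$, for all $d\le w^s$ and some $c_3>0$. Remove the factor $(d,h)$ and expand in characters $\chi$. If the conductor of $\chi$ does not divide $q$, then $e(rv/q)\chi(v)$ has mean zero on the units mod $dq$. The Siegel--Walfisz theorem, applied to the largest prime factor, then saves any fixed power of $L$. For the at most $q$ other characters, \eqref{eq:dist} and Hal\'asz's theorem save $L^{c_3}$. Hence $A(p+h)$ is also equidistributed to every modulus.

\end{document}
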